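\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\def\Pic{\operatorname{Pic}}
\def\Spec{\operatorname{Spec}}
\def\ord{\operatorname{ord}}
\def\PP{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\OO{{\mathcal O}}
\def\LL{{\mathcal L}}

\begin{document}

\title{Seshadri constants of very general Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14C20, 14H40, 14J28}
\keywords{Seshadri constant, Jacobian, symmetric square, nef cone}

\begin{abstract}
This paper shows that the Jacobian of a very general complex curve of large genus $g$ has Seshadri constant exactly $\sqrt g$. It also determines the nef cone of the symmetric square of a very general curve in every genus $g\ge4$, which completes the proof of a conjecture of Kouvidakis.
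\end{abstract}
\maketitle

\section*{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$, $J$ its Jacobian and $\theta$ the class of a theta divisor. Let $E$ be the exceptional divisor of the blow-up of $J$ at the origin. The {\it Seshadri constant} of $J$ is the number
$$\varepsilon(J):=\max\{s\mid \theta-sE\text{ is nef}\}.$$
Lazarsfeld [L1] proved that $\varepsilon(J)\le\sqrt g$. For very general $C$ he deduced from the work of Buser and Sarnak [BuS] a lower bound of order $\log g$, and he asked for the true behaviour of $\varepsilon(J)$ (see also [G, Open Problem 14]). The values for $g=2,3,4$ are $4/3$, $12/7$ and $2$ [S], [BaS], [D].

We will show that there is an integer $g_0$ such that
$$\varepsilon(J)=\sqrt g$$
for a very general curve of any genus $g\ge g_0$ (Theorem \ref{main}). In particular, Seshadri constants of abelian varieties can be irrational (Corollary \ref{irrational}). This answers a question recorded in [Ba], where they are shown to be rational in dimension two. Irrational Seshadri constants on rational surfaces were found recently in [LU].

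The upper bound comes from the surface $C-C\subset J$, and equality requires a certain class of square zero on the symmetric square $C^{(2)}$ to be nef. The conjecture of Kouvidakis predicts this for very general curves of genus $g\ge4$. It was proved for square $g$ in [K]. For $g\ge10$ it was reduced by Ciliberto and Kouvidakis [CK] to Nagata's conjecture, of which OpenAI has recently given a proof [O]. For $g=5,6,7,8$ only approximations were known, due to Ross [R] and Bastianelli [Bas]. We will prove the conjecture for all $g\ge4$ (Theorem \ref{square}).

Most of the work concerns the curves of $J$ which do not lie on $C-C$. We control them by a class $\Omega$ on a second blow-up of $J$, centred at $C-C$. It is enough to find one curve $C$ for which $\Omega$ is nef. A point of $J$ is a difference of two effective divisors of some degree $d$, and we argue according to the size of $d$:
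\begin{itemize}
\item for small $d$ we use a curve with a pencil of degree $\lfloor\sqrt g\rfloor$ (Theorem \ref{pencil}),
\item for large $d$ we use a deformation of that curve lying on a K3 surface (Theorem \ref{K3}).
\end{itemize}

There are six sections. The first two lead to the nef cone of $C^{(2)}$. The third collects intersection formulas for curves in $J$. The fourth and fifth treat the two kinds of special curves, and the last one combines the results.

We work over $\CC$ and put $a:=\sqrt g$ throughout. Our general references are [ACGH], [H] and [L2]. We often use the following consequence of the openness of ampleness: in a projective family over an irreducible base, a real divisor class which is nef on one fibre is nef on the generic fibre and on a very general fibre.

\section{Nef classes on blow-ups of surfaces}

In this section we establish two results of Nagata type. The $E_i$ denote the exceptional curves of the blow-up of a surface $X$ at very general points.

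\begin{Theorem}\label{blowup}
{\rm (a)} If $g\ge9$ and $\ell$ is a line in $X=\PP^2$, then $a\ell-E_1-\cdots-E_g$ is nef.\par
{\rm (b)} If $5\le g\le8$ and $X$ is the Jacobian of a very general curve of genus two, then
$(a-1)\theta-(a-2)E_0-E_1-\cdots-E_{g-2}$ is nef.
\end{Theorem}

Part (a) is due to OpenAI [O], and so is the strategy of degenerating first to a normal bundle and then to polynomials supported in a triangle (see also [T]). Bruce [Br] expressed the second degeneration through one component of a semistable curve whose dual graph is a cycle. For (b) we need other dual graphs and several components at once. Part (a) is included because it comes from the same argument.

\begin{Lemma}\label{triangle}
Let $0<n\le\beta$. Let $F(z,t)\ne0$ be a polynomial whose monomials $z^jt^i$ satisfy $j\le k$ and $(\beta-n)j\le i\le\beta j$. Let $\zeta_1,\ldots,\zeta_r\in\CC^*$ be distinct. Then $F$ has multiplicity at most $k\max\{\beta/r,n/\beta\}$ at one of the points $(1,\zeta_s)$.
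\end{Lemma}

\begin{proof}
Write $F=(z-1)^lF_1$ with $F_1(1,t)\ne0$. Newton polygons add under multiplication. Hence the monomials $z^jt^i$ of $F_1$ satisfy $j+l\le k$ and $(\beta-n)(j+l)\le i\le\beta j$. This gives
$$\beta(\beta-n)l/n\le i\le\beta(k-l).$$
Thus $l\le kn/\beta$, and $F_1(1,t)$ has at most $\beta(k-\beta l/n)$ zeros in $\CC^*$. At one of the given points the multiplicity of $F$ is therefore at most $l+\beta(k-\beta l/n)/r$. This is linear in $l$, with values $k\beta/r$ at $l=0$ and $kn/\beta$ at $l=kn/\beta$.
\end{proof}

Let $K=\CC((\tau))$. Let $\mathcal D$ be a regular smoothing over $\CC[[\tau]]$ of a connected projective nodal curve with smooth rational components $D_v$. Every such nodal curve has a regular smoothing. Let $D$ be the generic fibre, $\mathcal N$ a line bundle on $\mathcal D$ of positive degree on $D$, and $N=\mathcal N|_D$. For a function $\psi$ with rational values on the vertices of the dual graph we set
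$$n_v:=\deg\mathcal N|_{D_v}+\sum_{w}(\psi(w)-\psi(v)),$$
where $w$ runs over the neighbours of $v$, once for each edge. We call $v$ {\it marked} if $n_v\ne0$. We call $\psi$ {\it admissible} if every marked vertex has valence two and satisfies $n_v>0$, $\deg\mathcal N|_{D_v}=0$ and $\psi(v)\in\ZZ$. A {\it width} at a marked vertex $v$ is a number $\beta_v\ge n_v$ which is congruent to $\psi(w)-\psi(v)$ modulo $\ZZ$ for one of the two neighbours $w$.

\begin{Proposition}\label{degeneration}
Assume that $D$ lies on a smooth projective surface $X$ over $K$, that $N=\OO_D(D)$, and that $\psi$ is admissible. Choose a width $\beta_v$ and an integer $r_v\ge1$ for every marked $v$, and let $k\ge1$. Then there are distinct points $x_{v,s}\in X(\bar K)$, $1\le s\le r_v$, such that every member of $|kD|$ has multiplicity at most $k\max\{\beta_v/r_v,n_v/\beta_v\}$ at some $x_{v,s}$.
\end{Proposition}

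\begin{proof}
Let $Y$ be the total space of $N$ without its zero section. We view $V=\oplus_{j=0}^kH^0(D,N^j)$ as a space of functions on $Y$. We first find points of $Y$ with the stated property for all non-zero elements of $V$.

Let $v$ be marked. On $\mathcal D\setminus\cup_{w\ne v}D_w$, the line bundle $\tau^{-\psi(v)}\mathcal N$ defines a smooth model $\mathcal Y_v$ of $Y$. Its special fibre is a torus with coordinates $z,t$. Here $t$ is a coordinate on $D_v$ with the nodes at $0$ and $\infty$, and $z$ comes from a generator of $\mathcal N|_{D_v}$. Let $s_0,s_\infty$ be the values of $\psi(w)-\psi(v)$ at these nodes, so that $s_0+s_\infty=n_v$. We may assume that $\beta_v-s_\infty\in\ZZ$. Put $z'=zt^{s_\infty-\beta_v}$. Choose $r_v$ distinct points on the curve $z'=1$ and lift them to sections of $\mathcal Y_v$.

Let $F=\sum f_j\in V$ be non-zero. For $f_j\ne0$ put $u_j(v)=\ord_{D_v}f_j+j\psi(v)$. The horizontal part of the divisor of $f_j$ is effective. Intersecting it with $D_v$ we get
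$$\sum_w(u_j(w)-u_j(v))\le jn_v.$$
If $u_j$ attains its minimum at an unmarked vertex, it therefore does so at all its neighbours. Hence the minimum of $u_j(v)$ over all $j$ and $v$ is attained at a marked vertex $v$. It is an integer, and we make it zero by multiplying $F$ by a power of $\tau$.

Now $F$ is regular on $\mathcal Y_v$, with non-zero reduction $\bar F=\sum\bar f_j(t)z^j$. Since $u_j(w)\ge0$ at both neighbours of $v$, the poles of $\bar f_j$ at $0$ and $\infty$ have order at most $js_0$ and $js_\infty$. In the coordinates $z',t$, the polynomial $\bar F$ thus satisfies the hypothesis of Lemma \ref{triangle} for $n_v$ and $\beta_v$. Multiplicities do not drop under reduction, so our points have the required property.

To pass to $X$, let $L=\OO_X(D)$ and let $\sigma$ be an equation of $D$. The triples $(x,\zeta,e)$ with $x\in X$, $0\ne\zeta\in L_x$ and $\sigma(x)=e\zeta$ form a smooth family over the $e$-line. The fibre is $Y$ for $e=0$ and $X\setminus D$ otherwise. For $0\le j\le k$ choose sections $s_{j,i}$ of $L^j$ which restrict to a basis of the image of $H^0(X,L^j)\to H^0(D,N^j)$. For $e=0$ the functions $s_{j,i}/\zeta^j$ are independent elements of $V$. For $e\ne0$ they form a basis of $\sigma^{-k}H^0(X,L^k)$. The property in question is the injectivity of an evaluation map on jets. This is an open condition on $e$ and the points, so it holds for some $e\ne0$.
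\end{proof}

\begin{proof}[Proof of Theorem \ref{blowup}]
Let $D$ be a cubic in (a) and a theta divisor in (b). Up to a positive factor, our class $\Xi$ is obtained from $D$ by subtracting groups of $r_i$ exceptional curves with coefficient $m_i$. In (a) there is one group, with $(r_1,m_1)=(g,3/a)$. In (b) there are two, with
$$(r_1,m_1)=(1,1-m),\qquad (r_2,m_2)=(g-2,m),\qquad m=1/(a-1).$$
Put $n_i=r_im_i^2$ and $\beta_i=r_im_i$. Then $\sum n_i=D^2$, so $\Xi^2=0$, and $\beta_i/r_i=n_i/\beta_i=m_i$. We claim that the pairs $(n_i,\beta_i)$ can be approximated arbitrarily well by the pairs $(n_v,\beta_v)$ of an admissible function.

(a) Here $n_1=9$ and $\beta_1=3a\ge9$. Let $\beta\ge9$ be rational, and choose $c\in(0,1]$ congruent to $\beta$ modulo $\ZZ$. Take a cycle made of two chains from a vertex $v_0$ to a vertex $v$, of lengths $l,l'$ with $cl=(9-c)l'\in\ZZ$. Let $P$ be a section through $D_{v_0}$, embed $D$ in $\PP^2$ by $|3P|$, and put $\mathcal N=\OO(9P)$. Let $\psi$ vanish at $v_0$ and have slopes $-c$ and $c-9$ along the chains. Then $v$ is the only marked vertex, $n_v=9$, and $\beta$ is a width.

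(b) Take two vertices $v',v''$ joined by three chains, and let $\mathcal N$ be the relative dualizing sheaf. It has degree one at $v',v''$ and degree zero elsewhere. The curve $D$ has genus two, and $N$ is its normal bundle in its Jacobian. Let $n_1',n_2',c_1,c_2,c_3$ be positive rational numbers with $n_1'+n_2'=2$ and $c_1+c_2+c_3=1$. Put $\psi(v')=0$. On the third chain let $\psi$ have slope $-c_3$ for $l/c_3$ steps. On the $i$-th chain, $i=1,2$, let it have slope $-c_i$ for $l(1+n_i'-c_i)/c_i$ steps and then slope $n_i'-c_i$ for $l$ steps. All three chains give $\psi(v'')=-l$. For sufficiently divisible $l$ this is an admissible function. Its marked vertices are the two break points, where the differences $\psi(w)-\psi(v)$ are $c_i$ and $n_i'-c_i$.

Since $\beta_i>n_i$, it remains to find real $c_1,c_2>0$ with $c_1+c_2<1$ such that $\beta_i$ is congruent to $c_i$ or to $n_i-c_i$ modulo $\ZZ$. We take $c_1=\beta_1=1-m$. A suitable $c_2\in(0,m)$ is given by the following table, which proves the claim.
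$$\begin{array}{c|c|l}
g&m&\quad c_2\\ \hline
5&0.809\ldots&\beta_2-2=0.427\ldots\\
6&0.689\ldots&n_2-\beta_2+1=0.144\ldots\\
7&0.607\ldots&\beta_2-3=0.038\ldots\\
8&0.546\ldots&\beta_2-3=0.281\ldots
\end{array}$$

Fix integers $k\ge1$ and $\mu_i>km_i$. The existence of a member of $|kD|$ with multiplicity at least $\mu_i$ at all points of the $i$-th group, for every $i$, is a closed condition on $X$ and the points. By the claim and Proposition \ref{degeneration}, it fails at some geometric point of their irreducible parameter space. Hence $\Xi$ is not big for a very general choice. If a curve $G$ had $\Xi\cdot G<0$, then for small $e>0$ we would have $(\Xi-eG)^2>0$ and $(\Xi-eG)\cdot D>0$. Then $\Xi-eG$, and hence $\Xi$, would be big. So $\Xi$ is nef.
\end{proof}

\section{Nef cone of the symmetric square}

Let $f$ be the sum of the two fibre classes on the square of a curve, and let $\Delta$ be the diagonal. For a real number $s$ we set
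$$\Xi_s:=(s+1)f-\Delta.$$
In genus $g$ we have $\Xi_s^2=2(s^2-g)$. Let $x$ and $\delta/2$ denote the classes on $C^{(2)}$ which pull back to $f$ and $\Delta$.

\begin{Theorem}\label{square}
Let $C$ be a very general curve of genus $g\ge4$. Then $\Xi_a$ is nef. The nef cone of $C^{(2)}$ is spanned by $(\sqrt g+1)x-\delta/2$ and $(g-1)x+\delta/2$.
\end{Theorem}

We use the nodal degeneration of [CK] and [R], in the following form.

\begin{Lemma}\label{nodal}
Let $p_1,q_1,\ldots,p_r,q_r$ be distinct points on a smooth curve $D$ of genus $g-r$. Let $E'$ be the exceptional divisor of the blow-up of $D\times D$ at the $2r$ points $(p_i,q_i)$ and $(q_i,p_i)$. If $\Xi_s-E'$ is nef, then $\Xi_s$ is nef for a very general curve of genus $g$.
\end{Lemma}

\begin{proof}
Glue $p_i$ to $q_i$ for each $i$, and let $\mathcal C$ be a regular smoothing of the resulting curve over $\CC[[\tau]]$. A section of $\mathcal C$ extends the class $f$ to the fibre square of $\mathcal C$. Let $\mathcal Y$ be the blow-up of this fibre square along the diagonal. Then $\Xi_s$ extends to $\mathcal Y$.

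The ideal of the diagonal is invertible except at the points where both factors are at the same node. There the fibre square is $x_1y_1=x_2y_2$ and the ideal is $(x_1-x_2,y_1-y_2)$. So the blow-up inserts only curves, and the special fibre $\mathcal Y_0$ is an irreducible surface. On $D\times D$ this ideal becomes the ideal of $\Delta$ near $(p_i,p_i)$ and $(q_i,q_i)$, and the maximal ideal at $(p_i,q_i)$ and $(q_i,p_i)$. Hence the blow-up of $D\times D$ maps onto $\mathcal Y_0$, and $\Xi_s$ pulls back to $\Xi_s-E'$. Thus $\Xi_s$ is nef on $\mathcal Y_0$, therefore on the generic fibre, and therefore for a very general curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{square}]
For $D=\PP^1$, the class $\Xi_a$ is the pull-back of $a\ell$ under $D\times D\to D^{(2)}=\PP^2$. So Lemma \ref{nodal} applies for $g\ge9$ by Theorem \ref{blowup}(a), and for $g=4$ by the pencil of conics through four points.

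If $D$ has genus two, $D^{(2)}$ is the blow-up of $\Pic^2D$ at the canonical class. The classes $\theta$ and $E_0$ pull back to $3f-\Delta$ and $2f-\Delta$. So $(a-1)\theta-(a-2)E_0$ pulls back to $\Xi_a$. After a translation we may assume that the first point in Theorem \ref{blowup}(b) is the canonical class. Then Lemma \ref{nodal} applies for $5\le g\le8$.

The classes $x$ and $\delta$ span the N\'eron--Severi space of $C^{(2)}$ for very general $C$ [ACGH, Chapter VIII]. The class $\Xi_a$ is nef of square zero. The class $(g-1)f+\Delta$ is the pull-back of $\theta$ under the difference map, which contracts $\Delta$. So these two classes give the boundary rays of the nef cone.
\end{proof}

\section{Curves in Jacobians}

Here $C$ is any non-hyperelliptic curve of genus $g\ge3$. Let $Z_d\subset J$ be the closed set of differences of two effective divisors of degree $d$. Thus $Z_1=C-C$.

Let $\tilde J$ be the blow-up of $J$ at the origin. The difference map pulls back the ideal of the origin to that of $\Delta$ [L1], so it lifts to a map $C\times C\to\tilde J$. This map sends $\Delta$ to the canonical curve in $E=\PP^{g-1}$. Since $C$ has no $g^1_2$, it is an embedding, and it is transversal to $E$. Let $\hat J$ be the blow-up of $\tilde J$ along $C\times C$, with exceptional divisor $F$. We keep the letters $\theta$ and $E$ for the pull-backs to $\hat J$.

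Let $\Gamma$ be a smooth connected projective curve and $p:\Gamma\times C\to\Gamma$ the projection. All our inequalities are homogeneous, so we may replace $\Gamma$ by a finite cover at any time. We identify a morphism $P:\Gamma\to C$ with its graph and denote its degree by $u_P$. Then $P\cdot Q=\deg(P,Q)^*\Delta$ and $P^2=(2-2g)u_P$.

A morphism $\Gamma\to J$ is given by a line bundle $\LL$ on $\Gamma\times C$ of degree zero on the fibres of both projections. Since $-\theta$ is the class of the determinant of cohomology, we have
\begin{equation}\label{det}
\theta\cdot\Gamma=\deg R^1p_*(\LL\otimes M)-\deg p_*(\LL\otimes M)=-\LL^2/2
\end{equation}
for every line bundle $M$ on $C$. Let $d$ be the least integer such that $Z_d$ contains the image of $\Gamma$. We call $d$ the {\it level} of $\Gamma$. After a finite cover, $\LL=\OO(A-B)$ up to a pull-back from $\Gamma$, where $A$ and $B$ are sums of $d$ graphs and have no common component. If $A-B=\sum c_iP_i$, then
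\begin{equation}\label{theta}
\theta\cdot\Gamma=(g-1)\sum_i c_i^2u_{P_i}-\sum_{i<k}c_ic_k\,P_i\cdot P_k.
\end{equation}

If $d\ge2$, the morphism lifts to $\hat J$ with image not contained in $E\cup F$. We then put $m_0:=E\cdot\Gamma\ge0$ and $m_1:=F\cdot\Gamma\ge0$. These numbers can be bounded in two ways.

\begin{Proposition}\label{bounds}
Assume that $\Gamma$ has level $d\ge2$.\par
{\rm (a)} For every line bundle $M$ on $C$ and a general $L$ in the image of $\Gamma$,
$$\theta\cdot\Gamma\ge\big(h^0(M)-h^0(L\otimes M)-1\big)(m_0+m_1).$$\par
{\rm (b)} If the gonality of $C$ exceeds $d+1$, then $A\cdot B\ge dm_0+(d-1)m_1$.
\end{Proposition}

\begin{proof}
Let $t$ be a parameter at a point $\gamma\in\Gamma$. Let $\lambda_0,\lambda_1$ be the contributions of $\gamma$ to $m_0,m_1$, and assume that $\lambda=\lambda_0+\lambda_1>0$. Then $\LL$ is trivial modulo $t^{\lambda_0}$. We claim that $\LL\cong\OO(P-Q)$ modulo $t^\lambda$ for some formal arcs $P,Q$ in $C$.

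If $\lambda_1=0$ we take $P=Q$. Otherwise choose formal coordinates on $\tilde J$ in which $C\times C$ is a coordinate subspace. If $\lambda_0>0$, let one of the coordinates along $C\times C$ be an equation $y$ of $E$. Replace the normal coordinates of the arc $\Gamma$ by zero. This changes it only by multiples of $t^{\lambda_1}$ and gives an arc $(P,Q)$ in $C\times C$. When $\lambda_0>0$, the coordinates of $J$ at the origin are divisible by $y$, which is unchanged and has order $\lambda_0$. So the two arcs agree in $J$ modulo $t^\lambda$, as claimed.

(a) The sheaf $p_*(\LL\otimes M)$ embeds, by evaluation at points of $C$, in a sum of line bundles of degree zero. So its degree is at most zero. By Serre duality the same holds for the dual of $\mathcal R=R^1p_*(\LL\otimes M)$. Thus (\ref{det}) shows that $\theta\cdot\Gamma$ is at least the length of the torsion of $\mathcal R$.

Over the ring $\CC[t]/t^\lambda$, the module $\mathcal R/t^\lambda\mathcal R=H^1(M(P-Q))$ maps onto $H^1(M(P))$. The latter is the quotient of a free module of rank $h^1(M)$ by a cyclic submodule. So it has a free quotient of rank at least $h^1(M)-1$. Since $\mathcal R$ has rank $h^1(L\otimes M)$, its torsion at $\gamma$ has length at least $(h^1(M)-1-h^1(L\otimes M))\lambda$. Now sum over $\gamma$ and use Riemann--Roch.

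(b) The Abel--Jacobi maps of $C^{(d)}$ and $C^{(d+1)}$ are embeddings. Hence $A=B$ modulo $t^{\lambda_0}$ and $A+Q=B+P$ modulo $t^\lambda$. Let $N$ be the stalk of $p_*\OO_{A\cap B}$ at $\gamma$. Then $N/t^{\lambda_0}N$ is free of rank $d$ over $\CC[t]/t^{\lambda_0}$. The ideal of $B$ in $\OO_{B+P}$ is a cyclic module over $\CC[t]/t^\lambda$. So $N/t^\lambda N$ is the quotient of the free module $\OO_A/t^\lambda\OO_A$ of rank $d$ by a cyclic submodule. Thus $N$ has $d$ cyclic summands of length at least $\lambda_0$, of which $d-1$ have length at least $\lambda$. The sum of the lengths of the modules $N$ is $A\cdot B$.
\end{proof}

For curves inside $F$ we need the normal bundle of $C\times C$.

\begin{Lemma}\label{normal}
Let $\Gamma\to F$ be a morphism lying over $(P,Q):\Gamma\to C\times C$. There is a line subbundle $\Lambda$ of the vector bundle $R^1p_*\OO(P+Q)$ such that
$$F\cdot\Gamma=\deg\Lambda-P\cdot Q.$$
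Moreover, $E\cdot\Gamma=P\cdot Q$ and $\theta\cdot\Gamma=(g-1)(u_P+u_Q)+P\cdot Q$.
\end{Lemma}

\begin{proof}
By transversality, the normal bundle $N$ of $C\times C$ in $\tilde J$ is a quotient of the restriction of $T_{\tilde J}(-\log E)=H^1(\OO_C)\otimes\OO(-E)$. So $N(\Delta)$ is a quotient of the trivial bundle with fibre $H^1(\OO_C)$. At a point $(x,y)\notin\Delta$ it is the quotient by the tangent directions of $C$ at $x$ and $y$, which is $H^1(\OO_C(x+y))$. Two quotient bundles which agree on a dense open set are equal. So $N(\Delta)$ pulls back to $R^1p_*\OO(P+Q)$. The first formula follows because $F$ is the bundle of lines in $N$ and $\OO_F(F)$ is the tautological subbundle. The others follow from $E\cap(C\times C)=\Delta$ and (\ref{theta}).
\end{proof}

\section{Curves with a small pencil}

From now on $g$ is sufficiently large. We set
$$\Omega:=\theta-aE-6F,\qquad n:=\lfloor a\rfloor,\qquad b:=\frac g{n-1},\qquad d_0:=\lfloor g^{2/5}\rfloor.$$
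We also put $j:=a+1-n$ and $j':=b-a$. Then $1\le j<2$ and $j'=j+j^2/(n-1)<3$.

In this section $C$ has a morphism $\pi:C\to\PP^1$ of degree $n$ which is {\it simply branched}, meaning that every fibre has at least $n-1$ points.

\begin{Theorem}\label{pencil}
The class $\Omega$ is nef on the preimage of $Z_{d_0}$ in $\hat J$.
\end{Theorem}

\noindent{\it Remark.} The term in $F$ cannot be omitted. For these curves Lazarsfeld [L1] shows that $\varepsilon(J)\le gn/(g+n-1)$, which is less than $a$.\medskip

The monodromy group of $\pi$ is transitive and generated by transpositions, so it is the full symmetric group. Hence any rational function outside $\CC(\pi)$ generates $\CC(C)$ over $\CC(\pi)$. Since $(n-1)^2<g$, the Castelnuovo--Severi inequality shows that $C$ has gonality $n$. Furthermore, every section of $\pi^*\OO(2)$ comes from $\PP^1$. Otherwise $C$ would map birationally to an $n$-section of the total space of $\OO(2)$, and such a curve has arithmetic genus $(n-1)^2$.

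Part (a) of the next lemma is the argument of Kouvidakis [K].

\begin{Lemma}\label{pairs}
{\rm (a)} The class $\Xi_b$ is nef on $C\times C$.\par
{\rm (b)} If $P\ne Q$ and $\pi P=\pi Q$, then $u_P=u_Q$ and $P\cdot Q=2(b+1)u_P$.\par
{\rm (c)} If $Q_1,\ldots,Q_l$ are distinct and $\pi Q_1=\cdots=\pi Q_l\ne\pi P$, then
$\sum_iP\cdot Q_i\le n(u_P+u_{Q_1})$.
\end{Lemma}

\begin{proof}
Write $C\times_{\PP^1}C=\Delta+T$. The curve $T$ is irreducible, because the monodromy is doubly transitive. Its class is $nf-\Delta$. So it has degree $n-1$ over each factor, and $T\cdot\Delta=2(g+n-1)=2(b+1)(n-1)$. This gives (b), and also $\Xi_b\cdot T=0$. Since $\Xi_b=T+(b+1-n)f$, we get (a). For (c), the graphs of $\pi P$ and $\pi Q_1$ in $\Gamma\times\PP^1$ have intersection number $n(u_P+u_{Q_1})$. The preimage of the second graph contains $\sum Q_i$ and does not contain $P$.
\end{proof}

\begin{Proposition}\label{low}
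If $\Gamma$ has level $d$ with $2\le d\le d_0$, then $\Omega\cdot\Gamma\ge0$.
\end{Proposition}

\begin{proof}
Write $A-B=\sum c_iP_i$ with distinct $P_i$ and $c_i\ne0$. Divide the indices into classes according to the map $\pi P_i$.

Assume first that there is only one class and that all $|c_i|=1$. Let $u$ be the common degree of the $P_i$. If $\LL$ were trivial over a point $\gamma$, we would have $A_\gamma=B_\gamma$, and a fibre of $\pi$ would contain $2A_\gamma$. This is impossible because $d\ge2$. So $m_0=0$. By (\ref{theta}) and Lemma \ref{pairs}(b),
$$\theta\cdot\Gamma=2d(g+b)u,\qquad A\cdot B=2(b+1)d^2u.$$
Proposition \ref{bounds}(b) gives $m_1\le4(b+1)du$. Hence $\theta\cdot\Gamma\ge6m_1$, as required.

In all other cases we will show that
\begin{equation}\label{key}
\theta\cdot\Gamma\ge\frac ad\,A\cdot B.
\end{equation}
By Proposition \ref{bounds}(b), this implies $\theta\cdot\Gamma\ge am_0+am_1/2$, and so $\Omega\cdot\Gamma\ge0$.

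Put $w=a/d-1\ge1$. For $i\ne k$ let $\omega_{ik}=|c_ic_k|$ if $c_ic_k>0$, and $\omega_{ik}=w|c_ic_k|$ otherwise. By (\ref{theta}), the difference of the two sides of (\ref{key}) is
$$\Phi=(g-1)\sum_ic_i^2u_{P_i}-\sum_{i<k}\omega_{ik}\,P_i\cdot P_k.$$
For a class $y$ let $u_y$ be the common degree of its members, and put
$$l=\sum_{i\in y}|c_i|,\qquad q=\sum_{i\in y}c_i^2,\qquad I=\sum_{i,k\in y,\ i\ne k}\omega_{ik},$$
$$O=\sum_{i\in y,\ k\notin y}\omega_{ik},\qquad G=O-\sum_{k\notin y}\max_{i\in y}\omega_{ik}\ge0,$$
where $I$ is a sum over ordered pairs. For two different classes $y,y'$ let $M_{yy'}=\sum_{k\in y'}\max_{i\in y}\omega_{ik}$. By Lemma \ref{pairs}(c), applied in both directions,
$$\sum_{i\in y,\ k\in y'}\omega_{ik}\,P_i\cdot P_k\le n(u_y+u_{y'})\min\{M_{yy'},M_{y'y}\}\le nM_{yy'}u_y+nM_{y'y}u_{y'}.$$
Together with Lemma \ref{pairs}(b) this gives $\Phi\ge\sum_y\varphi_yu_y$, where
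$$\varphi_y=(g-1)q-(b+1)I-n(O-G).$$
Since $\sum_{k\ne i}\omega_{ik}=|c_i|(a-|c_i|)$, we have $I+O=al-q$. Therefore
$$\varphi_y=(g+a)(q-l)+jO-j'I+nG.$$
It suffices to show that $\varphi_y\ge0$. Recall that $d\le d_0=o(a)$.

If $q>l$, this follows from $I\le al\le2ad=o(g)$. So we may assume that $y$ consists of $\alpha$ indices with $c_i=1$ and $\beta$ indices with $c_i=-1$. By symmetry let $\alpha\le\beta$. Then $\alpha<d$, since the case $\alpha=\beta=d$ was treated at the beginning.

If $\alpha=0$, then $O=l(a-l)\ge3l(l-1)=3I$, and we are done. Let $\alpha\ge1$. There is an index $k\notin y$ with $c_k>0$, so $G\ge\alpha+w(\beta-1)$. If $\beta\ge2$, we get $G\ge w\beta/2$ and $I\le wl^2\le4wd\beta$, hence $nG\ge3I$. If $\alpha=\beta=1$, then $G\ge1$ and $I=2w\le a-2\le O$. In this case
$$\varphi_y\ge n-(j'-j)I\ge n-4a/(n-1)>0.\qedhere$$
\end{proof}

\begin{Proposition}\label{slope}
Let $P\ne Q$, and let $\Lambda$ be a line subbundle of $R^1p_*\OO(P+Q)$. Then $\deg\Lambda\le n(u_P+u_Q)$. If $\pi P=\pi Q$, then $\deg\Lambda\le nu_P$.
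\end{Proposition}

\begin{proof}
Let $e$ be the asserted bound. Let $Y\subset\Gamma\times\PP^1$ be the reduced union of the graphs of the non-constant maps among $\pi P$ and $\pi Q$, and let $l$ be the number of its components. We may assume that $\pi^*Y$ is a sum of distinct graphs. Let $G_0$ be the sum of the constant graphs among $P$ and $Q$, and put $G=G_0+\pi^*Y\ge P+Q$.

The bundle $\OO(G)$ is the exterior product of a line bundle $N$ of degree $e$ on $\Gamma$ and a line bundle $M$ on $C$ which embeds in $\pi^*\OO(2)$. So the sections of $M$ are functions of $\pi$. As $G_0$ contains no fibre of $\pi$, this gives $H^0(M)=H^0(\PP^1,\OO(l))$. If $\Lambda$ has non-zero image in $R^1p_*\OO(G)=H^1(M)\otimes N$, then $\deg\Lambda\le e$.

Assume that this image is zero. Over a general point of $\Gamma$, a generator of $\Lambda$ is then represented by a section of $\OO(G)|_{G-P-Q}$ which does not come from $H^0(M)$. Sections of $\OO(l)$ take arbitrary values at $l$ points. Hence there are two components $R,R'$ of $G-P-Q$, lying over the same component $y$ of $Y$, such that the restriction of our section to $R+R'$ does not come from $H^0(M)$. It follows that the natural map $\Lambda\to R^1p_*\OO(G-R-R')$ embeds $\Lambda$ in the subsheaf of rank one
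$$\mathcal K=\operatorname{coker}\big(p_*\OO(G)\to p_*(\OO(G)|_{R+R'})\big).$$
The image of $p_*\OO(G)$ here is $\OO(Y)|_y$. Say $y$ is the graph of $\pi P$. Then $G_0\cdot(R+R')\le2u_P$, and Lemma \ref{pairs}(b) yields
$$\deg\mathcal K=G\cdot(R+R')-R\cdot R'-Y\cdot y\le Y\cdot y-2bu_P.$$
Since $y^2=2nu_P\le2bu_P$, we obtain $\deg\Lambda\le\deg\mathcal K\le(Y-y)\cdot y\le e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pencil}]
By Proposition \ref{low}, only curves in $E$ or $F$ remain. The divisor $E\subset\hat J$ is the blow-up of $\PP^{g-1}$ along the canonical curve. On it $\theta$ is trivial and $-E$ is the hyperplane class. The canonical ideal is generated by quadrics and cubics, so $-3E-F$ is nef on $E$. Since $a\ge18$, so is $\Omega$.

Let $\Gamma$ map to $F$ but not to $E$, so that $P\ne Q$ in Lemma \ref{normal}. With $U=u_P+u_Q$ we have
$$\Omega\cdot\Gamma=(g-1)U-(a-7)P\cdot Q-6\deg\Lambda.$$
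We apply Lemma \ref{pairs} and Proposition \ref{slope}. If $\pi P\ne\pi Q$, both $P\cdot Q$ and $\deg\Lambda$ are at most $nU$. Hence $\Omega\cdot\Gamma\ge(a-1)jU\ge0$. If $\pi P=\pi Q$, then $P\cdot Q=(b+1)U$ and $\deg\Lambda\le nU/2$. Hence
$$\Omega\cdot\Gamma\ge\big(6(b+1)-3n-(a-1)j'\big)U\ge0.\qedhere$$
\end{proof}

\section{Curves on K3 surfaces}

We now deform the curves of the preceding section so as to control all levels.

\begin{Theorem}\label{K3}
For every sufficiently large $g$ there is a non-hyperelliptic curve of genus $g$ for which $\Omega$ is nef on $\hat J$.
\end{Theorem}

We say that a line bundle {\it separates} a finite subscheme if the restriction map on sections is surjective. We use two known results. Every even lattice of signature $(1,2)$ is the Picard lattice of a projective K3 surface [M, Corollary 2.9]. If $L$ is a nef line bundle on a K3 surface with $L^2\ge4l+1$, and $L$ has degree at least $2l$ on every curve, then $L$ separates all subschemes of length $l$. The latter is a special case of the theorem of Beltrametti and Sommese [BeS].

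\begin{Lemma}\label{surface}
There are a K3 surface $S$, an ample class $H$ with $H^2=2h$ and a smooth curve $C\subset S$ of genus $g$ such that:\par
{\rm (a)} $h\ge g^{3/4}$ and $H\cdot C=O(g^{7/8})$;\par
{\rm (b)} every effective divisor $Z$ with $H\cdot Z\le3H^2$ is linearly equivalent to a multiple of $H$;\par
{\rm (c)} the restriction $H^0(S,H^i)\to H^0(C,H^i)$ is bijective for $1\le i\le9$;\par
{\rm (d)} $H$ separates all subschemes of length at most $3a$, and the gonality of $C$ exceeds $3a$;\par
{\rm (e)} $\Xi_b$ is nef on $C\times C$, and $\Omega$ is nef on the preimage of $Z_{d_0}$.
\end{Lemma}

\begin{proof}
Put $k=\lfloor g^{1/8}\rfloor$, $h=\lceil2g/k^2\rceil$ and $e=\lfloor n/k\rfloor$. Consider the even lattice with basis $H,C,G$ and
$$H^2=2h,\quad H\cdot C=2kh,\quad C^2=2g-2,\quad G^2=0,\quad G\cdot H=e,\quad G\cdot C=n.$$
Then (a) holds. The class $R=C-kH$ is orthogonal to $H$, and $R^2=-2h'$ with $h'=k^2h-g+1\sim g$. The component $G_1$ of $G$ orthogonal to $H$ and $R$ satisfies
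$$G_1^2=-\frac{e^2}{2h}+\frac{(n-ke)^2}{2h'}=-\frac14+o(1).$$
So the signature is $(1,2)$, and the lattice is $\Pic S_0$ for a K3 surface $S_0$.

We claim that a class $Z=xH+yC+zG$ with $Z^2\ge-2$ and $|C\cdot Z|\le n$ is a multiple of $G$. Denote by a prime the projection to the negative definite space $C^\perp$. We have $-Z'^2\le2+n^2/(2g-2)\le3$. The component of $Z'$ along $G_1$ is $zG_1$, so $|z|\le4$. Now $Z'=xH'+zG'$, where $-G'^2\le1$ and $-H'^2\sim2h$. This forces $x=0$. Then $|y|(2g-2)\le5n$, so $y=0$.

In particular, no $(-2)$-class is orthogonal to $C$. After applying reflections and a sign, we may assume that $C$ is ample. Then $G$ is effective, and the claim shows that all members of $|G|$ are integral. So $|G|$ is an elliptic fibration with integral fibres. The claim also shows that $C$ has degree at least $n$ on every curve. Hence $C$ separates subschemes of length four. A general $C_0\in|C|$ is thus smooth and misses the singular points of the fibres. It contains no divisor of the form $3x_1$ or $2x_1+2x_2$ on the smooth part of a fibre, because these move in families of dimension two and three and impose three and four conditions. So $|G|$ induces a simply branched map of degree $n$ on $C_0$. By Lemma \ref{pairs}(a) and Theorem \ref{pencil}, $C_0$ satisfies (e).

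Now deform $S_0$ in an irreducible family on which $H$ and $C$ remain line bundles and whose very general member $S$ has Picard group $\ZZ H\oplus\ZZ C$. This is possible because that sublattice is primitive (see [H, Chapters 6 and 17]). The class $C$ remains ample and has no higher cohomology, so $C_0$ deforms along. A very general curve $C\subset S$ in the resulting family still satisfies (e).

Let $Z=xH+yR$ be an irreducible curve on $S$ with $y\ne0$. From $Z^2\ge-2$ we get $hx^2\ge(h'-1)y^2$, hence $|x|\ge0.7k|y|$. So $(k-9)h|x|>h'|y|$. Since
$$(C-iH)\cdot Z=2\big((k-i)hx-h'y\big)$$
is positive for $i=0$, we have $x>0$, and it is positive for $0\le i\le9$. Moreover, $H\cdot Z\ge0.7kH^2$. By the Nakai--Moishezon criterion, $H$ and $C-iH$ are ample for $0\le i\le9$. This gives (b), and (c) follows from Kodaira vanishing. Finally, $H$ and $C$ have degree at least $2h$ on every curve of $S$. So both separate subschemes of length at most $3a$. Since $\OO_C(C)$ is the canonical bundle of $C$, Riemann--Roch gives (d).
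\end{proof}

On such a curve, the points of $J$ which behave cohomologically almost like the origin are differences of short divisors.

\begin{Proposition}\label{short}
Let $C$ be as in Lemma \ref{surface} and $s=\lceil a\rceil$. If $L\in J$ satisfies
$$h^0(C,L\otimes H)\ge h^0(C,H)-s,\qquad h^0(C,L\otimes H^4)\le h^0(C,H^4)+1,$$
then $L\in Z_s$.
\end{Proposition}

\begin{proof}
For $1\le i\le9$ let $W_i=H^0(S,H^i)=H^0(C,H^i)$. It has dimension $hi^2+2$. Put $V=H^0(C,L\otimes H)$ and fix $0\ne\phi\in V$. For $0\ne\psi\in V$, the subspaces $\phi W_3$ and $\psi W_3$ of $H^0(C,L\otimes H^4)$ intersect non-trivially, because $2(9h+2)>16h+3$. So $\psi/\phi$ is the restriction to $C$ of a quotient of two elements of $W_3$. This rational function on $S$ is unique, because $W_6$ restricts injectively to $C$. It depends linearly on $\psi$, because $W_9$ does. We obtain a space $V'\cong V$ of rational functions on $S$, which contains the constants.

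The polar divisor of a general element of $V'$ bounds the poles of all elements. It is non-zero and is contained in a member of $|3H|$. By Lemma \ref{surface}(b), it is the divisor of some $\sigma_0\in W_c$ with $1\le c\le3$. The space $V''=\sigma_0V'\subset W_c$ contains $\sigma_0$ and a section $\sigma_1$ having no common component with $\sigma_0$. Multiplication by $\phi/\sigma_0$ embeds $\sigma_0W_3+\sigma_1W_3$ in $H^0(C,L\otimes H^4)$. If $c\ge2$, this sum has dimension
$$2\dim W_3-h^0(S,H^{3-c})\ge17h+2>16h+3,$$
which is impossible. So $c=1$, and $V''$ has codimension at most $s$ in $W_1$.

Now $\phi/\sigma_0$ is a rational section of $L$. Let $A-B$ be its divisor, with $A$ and $B$ effective and disjoint. Every element of $V''$ vanishes on $B$, since its product with $\phi/\sigma_0$ is regular. By Lemma \ref{surface}(d), this forces $\deg B\le s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{K3}]
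Let $C$ be as in Lemma \ref{surface}, and suppose that $\Omega\cdot\Gamma<0$ for some $\Gamma\to\hat J$. By Lemma \ref{surface}(e), $\Gamma$ has level $d>d_0$. We have $\theta\cdot\Gamma<a(m_0+m_1)$. Proposition \ref{bounds}(a) with $M=H$ shows that a general $L$ in the image of $\Gamma$ satisfies the first hypothesis of Proposition \ref{short}. The image meets $Z_1$, because $m_0+m_1>0$. The second hypothesis holds at every point of $Z_1$, hence at $L$ by semicontinuity. Therefore $d\le\lceil a\rceil$.

Write $A+B=P_1+\cdots+P_{2d}$, with repetitions allowed. Put
$$U=\sum_iu_{P_i},\qquad X=A\cdot B\ge0,\qquad W=\sum_{i<k}P_i\cdot P_k-X.$$
By (\ref{theta}),
$$\theta\cdot\Gamma=(g-1)U-W+X.$$
Since $\Xi_b$ is nef, we have $X\le(b+1)dU$. Since $H$ separates subschemes of length $2d$, the vector bundle $p_*(H|_{A+B})$ is globally generated. Its degree is $(H\cdot C)U-W-X$. Hence
$$W+X\le(H\cdot C)U=O(g^{7/8})U.$$

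If $W\le-g^{7/8}U$, then $a(b+1)<g+4a$ gives
$$\theta\cdot\Gamma\ge(g-1+g^{7/8})U\ge a(b+1)U\ge aX/d.$$
If $W>-g^{7/8}U$, then $W$ and $X$ are both $O(g^{7/8})U$. So $\theta\cdot\Gamma\ge gU/2$, whereas $d>g^{2/5}$ gives $aX/d=O(g^{39/40})U$. Thus (\ref{key}) holds in both cases. Proposition \ref{bounds}(b) applies by Lemma \ref{surface}(d) and yields $\Omega\cdot\Gamma\ge0$, a contradiction.
\end{proof}

\section{Seshadri constant of the Jacobian}

The preceding results now combine as follows.

\begin{Theorem}\label{main}
There is an integer $g_0$ such that the Jacobian $J$ of a very general curve of genus $g\ge g_0$ satisfies $\varepsilon(J)=\sqrt g$.
\end{Theorem}

\begin{proof}
The varieties $\hat J$ form a smooth projective family over any family of non-hyperelliptic curves. By Theorem \ref{K3} and the irreducibility of the moduli space of curves, $\Omega$ is nef for a very general $C$. Let $\Gamma$ be an irreducible curve in $\tilde J$. If $\Gamma\not\subset C\times C$, its strict transform $\hat\Gamma$ is not contained in $F$. Hence
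$$(\theta-aE)\cdot\Gamma=\Omega\cdot\hat\Gamma+6F\cdot\hat\Gamma\ge0.$$
On $C\times C$ the class $\theta-aE$ restricts to
$$(g-1)f+\Delta-a\Delta=(a-1)\Xi_a,$$
which is nef by Theorem \ref{square}. So $\theta-aE$ is nef and $\varepsilon(J)\ge\sqrt g$. The opposite inequality is Lazarsfeld's bound [L1].
\end{proof}

\begin{Corollary}\label{irrational}
For every $g\ge g_0$ which is not a square, there is a principally polarized abelian variety of dimension $g$ with irrational Seshadri constant.
\end{Corollary}

\noindent{\it Remark.} The assumption that $g$ is large enters only in Sections 4 and 5. We have not computed $g_0$, and we do not know whether $\varepsilon(J)=\sqrt g$ holds for a very general curve of every genus $g\ge4$.

\section*{References}

\noindent [ACGH] E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, Geometry of algebraic curves I, Springer-Verlag, 1985.\par
\noindent [Bas] F. Bastianelli, On symmetric products of curves, Trans. Amer. Math. Soc. 364 (2012), 2493--2519.\par
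\noindent [Ba] Th. Bauer, Seshadri constants and periods of polarized abelian varieties (with an appendix by Th. Bauer and T. Szemberg), Math. Ann. 312 (1998), 607--623.\par
\noindent [BaS] Th. Bauer and T. Szemberg, Local positivity of principally polarized abelian threefolds, J. Reine Angew. Math. 531 (2001), 191--200.\par
\noindent [BeS] M. Beltrametti and A. J. Sommese, Zero cycles and $k$-th order embeddings of smooth projective surfaces, in: Problems in the theory of surfaces and their classification, Sympos. Math. 32, Academic Press, 1991, 33--48.\par
\noindent [Br] J. Bruce, A tropical viewpoint on the Nagata--Biran--Szemberg conjecture, preprint, 2026, arXiv:2610.41931.\par
\noindent [BuS] P. Buser and P. Sarnak, On the period matrix of a Riemann surface of large genus, Invent. Math. 117 (1994), 27--56.\par
\noindent [CK] C. Ciliberto and A. Kouvidakis, On the symmetric product of a curve with general moduli, Geom. Dedicata 78 (1999), 327--343.\par
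\noindent [D] O. Debarre, Seshadri constants of abelian varieties, in: The Fano Conference, Univ. Torino, 2004, 379--394.\par
\noindent [G] S. Grushevsky, Geometry of $\mathcal A_g$ and its compactifications, arXiv:0711.0094.\par
\noindent [H] D. Huybrechts, Lectures on K3 surfaces, Cambridge University Press, 2016.\par
\noindent [K] A. Kouvidakis, Divisors on symmetric products of curves, Trans. Amer. Math. Soc. 337 (1993), 117--128.\par
\noindent [LU] A. Laface and L. Ugaglia, Irrational Seshadri constants from dihedral orbits, preprint, 2026, arXiv:2609.26521.\par
\noindent [L1] R. Lazarsfeld, Lengths of periods and Seshadri constants of abelian varieties, Math. Res. Lett. 3 (1996), 439--447.\par
\noindent [L2] R. Lazarsfeld, Positivity in algebraic geometry I, Springer-Verlag, 2004.\par
\noindent [M] D. R. Morrison, On K3 surfaces with large Picard number, Invent. Math. 75 (1984), 105--121.\par
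\noindent [O] OpenAI, Nagata's conjecture for plane curves, preprint, September 2026, github.com/openai/math.\par
\noindent [R] J. Ross, Seshadri constants on symmetric products of curves, Math. Res. Lett. 14 (2007), 63--75.\par
\noindent [S] A. Steffens, Remarks on Seshadri constants, Math. Z. 227 (1998), 505--510.\par
\noindent [T] J. Tevelev, On OpenAI's proof of the Nagata conjecture, preprint, 2026, arXiv:2610.30050.
\end{document}
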